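# Long-time derivation of the ternary Boltzmann equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ampatzoglou and Pavlović introduced a deterministic gas with three-particle collisions and studied its kinetic limit for a short time. We prove the kinetic limit on every time interval on which the limiting ternary Boltzmann equation has a solution with a Gaussian bound. Neither the time nor the data need be small. All marginals converge in $L^1$, and the law of large numbers fails with probability smaller than any power of $N$.

## 1. The result

### The system and the equation

Let $d\ge2$ and $N^2\varepsilon^{2d-1}=1$. Any other constant on the right is reached by rescaling space and time.

A particle has a state $z=(x,p)$, where $p=(v,\theta)$, $x,v\in\mathbb R^d$, and $\theta\in[0,1]$ is a constant mark. A measurable rule selects one element from each set of three marks. The corresponding particle is the *centre* of the triple.

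Fix a real matrix $\mathsf M=\begin{pmatrix}a&a'\\a'&a\end{pmatrix}$ of determinant $1$. For a triple with centre $i$ put
$$y=\mathsf M(x_j-x_i,\;x_k-x_i),\qquad u=\mathsf M(v_j-v_i,\;v_k-v_i).$$
The $N$ particles move freely, subject to $|y|\ge\varepsilon$ for all triples. When $y=\varepsilon\omega$ with $\omega\in S^{2d-1}$, the vector $(v_i,v_j,v_k)$ is reflected specularly in the hypersurface $|y|=\varepsilon$. A star denotes this reflection.

The initial law $P_N$ is $f_0^{\otimes N}$ conditioned on the constraints. Let $F_N^{(j)}(t)$ be the $j$-particle marginal at time $t$. The kinetic equation is
$$(\partial_t+v\cdot\nabla_x)f=Q^+(f)-\nu[f]f,\qquad f(0)=f_0,\tag{1}$$
where
$$Q^+(f)=\frac12\int(\omega\cdot u)_+f(p^*)f(p_1^*)f(p_2^*)\,d\omega\,dp_1dp_2,\qquad \nu[f]=\frac12\int(\omega\cdot u)_+f(p_1)f(p_2)\,d\omega\,dp_1dp_2 .$$

For $f_0$ independent of $\theta$, this covers three models.

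* Take $\mathsf M=I$ and let the smallest mark be the centre. After relabelling by increasing marks, this is exactly the particle system, scaling and conditioned initial law of [AP1].
* Take $\mathsf M=I$ and a rule invariant under rotations of $\mathbb R/\mathbb Z$, such as choosing the mark not adjacent to the longest arc. Then $\theta$ drops out, and (1) is the symmetrized ternary equation of [AGPT] with kernel proportional to $|\omega\cdot u|$.
* Take $\mathsf M^2=3^{-1/2}\begin{pmatrix}2&-1\\-1&2\end{pmatrix}$. This gives the symmetric ternary distance of [APW], and the marks play no role.

**Theorem 1.** *Let $f_0$ be a probability density, uniformly continuous in $x$ uniformly in $p$, with $f_0\le C\langle x\rangle^{-d-1}\mathrm e^{-\beta|v|^2}$ for some $\beta>0$. Let $T<\infty$ be arbitrary. Suppose that (1), integrated along characteristics, has a solution on $[0,T]$ with $0\le f\le C\mathrm e^{-\beta|v|^2}$. Then, for all $j\ge1$ and $g,\zeta>0$:*

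1. *$\displaystyle\sup_{t\le T}\|F_N^{(j)}(t)-f(t)^{\otimes j}\|_{L^1}\to0$ as $N\to\infty$.*
2. *Uniformly in $t\le T$ and in measurable $\varphi$ with $|\varphi|\le1$,*
$$P_N\Big(\Big|\frac1N\sum_i\varphi(z_i(t))-\int\varphi f(t)\Big|>\zeta\Big)=O(N^{-g}).$$
3. *With probability $1-O(N^{-g})$, the backward collision history of every particle on $[0,T]$ contains $O(\log N)$ collisions.*

### Previous results and what is new

The main theorem of [AP1] gives convergence in observables for a short time. It was extended to binary–ternary collisions in [AP2] and to collisions of arbitrary order in [APW], again for a short time. Global solutions of the kinetic equations are known near vacuum [AGPT] and, in the binary–ternary case, near equilibrium [HXX].

Derivations on the whole lifespan of a regular solution are known for pair interactions. Deng, Hani and Ma treated hard spheres [DHM]. Short-range potentials were treated by Deng, Jiang and Wu [DJW] and in a preprint of OpenAI discussed there.

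To my knowledge, Theorem 1 is the first derivation of a Boltzmann equation of order higher than two, from deterministic dynamics, beyond a short time. It also replaces convergence in observables by $L^1$ convergence. It gives no rate in part 1, and it treats only conditioned product data.

The theorem of [AP1] concerns a hierarchy obtained there formally from the Liouville equation. We work with the flow itself, and this causes three differences.

* The flow of [AP1] does not preserve symmetry in the labels. The relative label $\theta$ therefore survives in (1), and particles collide both as centres and as non-centres.
* The factor $(1+\omega_1\cdot\omega_2)^{-1/2}$ in the kernel of [AP1] is absent. It comes from the unit normal and cancels against the surface element.
* That hierarchy has no term in which two tracked particles collide with a third, untracked one. We must control these collisions. A close pair undergoes them at the divergent rate $N\varepsilon^{d-1}=\varepsilon^{-1/2}$.

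### Method

We use no cumulant expansion or cutting algorithm. Convexity of the obstacles gives a determinant inequality for collision histories (§4). It controls close pairs and shows that histories of logarithmic size have boundedly many cycles (§5). We then bound the probability that such a history is undisturbed by the other particles (§7).

Several ideas are borrowed: time layers from [DHM], backward clusters and Wild sums from [APST], rigid translation of clusters from [BGSS], and convex fronts from Sinai's theory [SC]. Section 7 adapts the proof of Janson's inequality in [BS] and the alternating bounds of [KS].

## 2. Preliminaries

Put $L=\log N$, $\delta=\varepsilon^{1/100}$ and $\nu=\nu[f]$. Fix $g$, and call an event *likely* if its probability is $1-O(N^{-g})$. All other parameters are fixed before $N\to\infty$. Constants $C,c>0$ may depend on the model, $f$ and $T$.

Adding a particle multiplies the normalizing constant of $P_n$ by at least $1-CN\varepsilon^d=1-C\varepsilon^{1/2}$. Hence, for $n\le N$ and any set $B$ of $O(L)$ labels,
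$$P_n\le 2\,f_0^{\otimes B}\otimes P_{n-|B|}.\tag{2}$$
In particular it is likely that all initial speeds are at most $L$. We include this in every likely event.

We use the following theorem of Burago, Ferleger and Kononenko [BFK]. *Let $W_1,\dots,W_j$ be smooth convex obstacles in Euclidean space, with nonempty intersection and $\operatorname{dist}(\cdot,\bigcap W_i)\le C\max_i\operatorname{dist}(\cdot,W_i)$. Then the number of reflections of a billiard trajectory is bounded in terms of $j$ and $C$.*

Modulo common translations, the intersection of our obstacles is bounded and contains a ball, which implies the hypothesis. By scaling, the number of collisions of $n$ isolated particles is bounded in terms of $n$ alone. By the standard argument (see [AP1, §3]), the flow is defined almost everywhere, without grazing or simultaneous collisions.

**A linear estimate.** Let $\Phi=\chi(x)\exp(\Lambda t-\beta(t)|v|^2)$, where $\beta(t)\in(0,\beta)$ decreases linearly and $|\nabla\log\chi|\le d+1$. Consider a gain or loss term with one factor bounded by $\Phi$ and the other two by $C\mathrm e^{-\beta(t)|v|^2}$. By conservation of energy it is at most $C'\langle v\rangle\Phi$, even if positions are shifted by $O(\varepsilon)$.

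For large $\Lambda$, $(\partial_t+v\cdot\nabla_x)\Phi$ exceeds any given multiple of $\langle v\rangle\Phi$. So these terms, integrated along characteristics, define operators of arbitrarily small norm for $\sup|\cdot|/\Phi$.

Apply this to $f$ with $\chi=\langle x\rangle^{-d-1}+\iota$ and let $\iota\downarrow0$. Apply it also to spatial differences of $f$, with $\chi=1$. After decreasing $\beta$, we find that $f\le C\langle x\rangle^{-d-1}\mathrm e^{-\beta|v|^2}$ and that $f$ is uniformly continuous in $x$. Also $\int f(t)=1$ by the usual change of variables, and $\nu\le a_0\langle v\rangle$ for some $a_0$. Set
$$\phi=\langle x\rangle^{-d-1/2}\mathrm e^{-\beta(2-t/T)|v|^2/4},\qquad G=\langle x\rangle^{-d-1/2}\mathrm e^{-\beta|v|^2/8}.$$
Then $f\le C\phi$ and $\phi(t,x,v)\le CG(x-tv,v)$.

## 3. Diagrams

### Definitions

Given initial data, we construct possible trajectories, whether or not the flow follows them.

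Each particle has an *initial line*, its free trajectory, born at time $0$. Three lines of distinct particles form a *vertex* $e$ if they reach $y=\varepsilon\omega_e$, with $\omega_e\cdot u_e<0$, at a time $t_e\le T$ later than their births. Reflection gives three outgoing lines born at $t_e$. The three incoming and three outgoing lines are *incident* to $e$. Lines are extended affinely to all times. Put $b_e=|\omega_e\cdot u_e|$, and let $s_e$ be $t_e$ minus the latest birth of an incoming line.

The *past* of a line or vertex is the set of vertices used to construct it; a vertex belongs to its own past. Its *support* is the set of particles used. It is *real* if it occurs in the flow.

A line is a *tree* if, at each vertex of its past, the incoming lines have disjoint supports. A tree is *$m$-tame* if:

* its past has at most $m$ vertices;
* at each of them the incoming velocities are pairwise at least $1/m$ apart;
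* these velocities and its own have norm at most $m$.

A vertex is $m$-tame if its incoming lines are $m$-tame trees with disjoint supports and with velocities pairwise at least $1/m$ apart.

A *diagram* is a finite set of particles and vertices containing the pasts and supports of its vertices. Its lines are the corresponding initial and outgoing lines. An *order* lists its vertices compatibly with pasts.

Add the vertices in order. Let $k_e$ be the number of connected components met by the incoming lines of $e$ just before it is added. Call $e$ a *$k_e$-merge* if $k_e\ge2$, and *cyclic* if $k_e\le2$. With $n$ particles, $r$ vertices and $n_0$ components, the cycle rank is
$$\rho=\sum_e(3-k_e)=2r-n+n_0 .$$
Two lines are *first joined at $e$* if $e$ is the first vertex after which both are present and connected.

For a merge, let $n_e$ be the number of particles in the second largest of the merged components. Induction gives $\prod n_e\le2^{n-1}/n$ for a connected diagram. So always
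$$\prod n_e\le2^n.\tag{3}$$

An **$(A,m)$-diagram** is a diagram such that:

* it has at most $AL$ particles and at most $AL$ vertices;
* every vertex is real or $m$-tame;
* every line is incoming to at most $m$ vertices;
* every component, except possibly one, contains a label $\le AL$.

The *type* $\sigma$ of such a diagram records its unlabelled structure and which vertices are real. It also records the particle of smallest label in each component, and the order of these labels. Encoding a spanning forest and the remaining edges shows that there are at most $C^RR^{CM}$ types with $n+r\le R$ and $\rho\le M$.

Let $\Omega_\sigma$ be the set of data of $n$ particles for which all vertices of $\sigma$ exist and those recorded as non-real are $m$-tame. Other contacts are ignored. Put
$$d\mu_\sigma=N^{n-n_0}G^{\otimes n}\mathbf 1_{\Omega_\sigma}\,dz_1\cdots dz_n .$$
Summing over labels and using (2), for any function $F\ge0$ of these data,
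$$\mathbb E\sum_{(A,m)\text{-diagrams of type }\sigma}F\le C^nN2^{AL}\int F\,d\mu_\sigma .\tag{4}$$
All types below have $n+r=O(L)$.

### Accidents

Fix an order, and suppose the initial speeds are at most $L$. By conservation of energy, all lines then have speed at most $L^2$.

Two lines *meet* if they come within $\delta^6$ at some time in $[0,T]$. A family of lines is *generic* if its velocities are pairwise at least $\delta$ apart and
$$|(v_1-v_2)\wedge(v_3-v_4)|\ge\delta^3$$
for any two different pairs of its lines.

At a 3-merge, put $\hat\ell=\ell$ for an outgoing line. For a line in one of the three old components, let $\hat\ell$ be the incoming line of that component. The pairs first joined there are those with $\hat\ell\ne\hat\ell'$.

We define *accidents* and *regular* lines recursively, going first through the initial lines. An initial line is an accident if adding it to the earlier regular lines destroys genericity. Otherwise it is regular. A 3-merge $e$ is an accident in any of the following cases.

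* **(a)** Two incoming velocities are within $\sqrt\delta$.
* **(b)** Adding its outgoing lines to the earlier regular lines destroys genericity, or an outgoing velocity is within $\delta$ of the velocity of any earlier line.
* **(c)** The time $t_e$ is within $\delta$ of the time of an earlier vertex; or, at time $t_e$, an incoming line is within $\delta^6$ of a line of its own component whose velocity differs from its own by at least $\delta^2$.
* **(d)** Two lines first joined at $e$ meet, although $|(v_{\hat\ell}-v_{\hat\ell'})\wedge(v_\ell-v_{\ell'})|\ge\delta^5$.

Otherwise $e$ is *ordinary* and its outgoing lines are regular. All remaining lines are *irregular*. If some initial speed exceeds $L$, we count no accidents.

**Lemma 2.** *In an $(A,m)$-diagram the following hold.*

*(i) If there are at most $k$ accidents and 2-merges in total, a family of pairwise meeting regular lines in one component has at most $16+35k$ members.*

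*(ii) Suppose $k_e=1$ and the incoming lines of $e$ are regular. Let $J(e)$ be the first vertex after which all three are present and connected. Then $J(e)$ is not an ordinary vertex with regular incoming lines.*

*Proof.* At an ordinary vertex, let $w$ be the difference of two incident velocities, so that $|w|\ge\delta$. At most one pair of regular lines satisfies $|w\wedge(v_\ell-v_{\ell'})|<\delta^5$. Indeed, two such pairs would have mutual wedge product at most $CL^2\delta^4<\delta^3$.

By (d), at most $15$ pairs of regular lines are first joined there and meet. If the incoming lines are regular, these pairs consist of incident lines.

For (i), suppose an ordinary vertex first joins some members of the family, and the resulting component contains $j$ members. At least $j-1$ pairs are first joined, so $j\le16$. Any other merge combines at most three components and three new lines. Induction gives the bound.

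For (ii), each incoming line of $e$ belongs to a meeting pair first joined at $J(e)$. If the claim failed, all three would be incident to $J(e)$. They cannot all be incoming there, since $e\ne J(e)$. They cannot all be outgoing, by convexity. In the remaining case their supports intersect. Then $e$ is real, hence so is $J(e)$, and one line ends at two real vertices. This is impossible. ∎

### Integration

Fix the initial velocities $V$ and the marks. Translating a current component preserves its vertices.

At a 3-merge, the relative translations have measure $\varepsilon^{2d-1}b_e\,dt_e\,d\omega_e$. At a 2-merge, the lone particle lies on a sphere of radius $\varrho\le C\varepsilon$ that moves with normal speed at most $C\varepsilon b_e/\varrho$. Its translations therefore have measure at most $C\varepsilon^{d-1}b_e\,dt_e\,d\omega'_e$, with $\omega'_e\in S^{d-1}$.

Integrating the last translation of each component against $G$ gives
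$$d\mu_\sigma\le C^n\mathrm e^{-\beta|V|^2/8}dV\,d\theta\prod_{k_e=3}b_e\,dt_e\,d\omega_e\prod_{k_e=2}\varepsilon^{-1/2}b_e\chi_e\,dt_e\,d\omega'_e .\tag{5}$$
Here $\chi_e$ indicates that the two incoming lines from the same component are within $C\varepsilon$ at time $t_e$.

For each merge, let $\psi_e\ge0$ be a function of $t_e$ and of the earlier data, invariant under Galilean changes of frame of each component present before $e$. Assume $\int\psi_e\,dt_e\le C$, and at 3-merges also $\int\psi_e^2\,dt_e\le L^2$. Let $d\pi$ be the right side of (5) with each factor $b_e$ or $\varepsilon^{-1/2}b_e\chi_e$ replaced by $\psi_e$.

**Lemma 3.** $\displaystyle\int\varepsilon^{-c\,\#\mathrm{accidents}}\prod_{k_e\ge2}(1+|u_e|^{-1/2})\,d\pi\le C^n$.

*Proof.* By Cauchy–Schwarz we may treat separately the velocity factors together with (a), and the other accidents.

*Velocity factors and (a).* Decompose the Gaussian vector $V$ orthogonally into the differences of mean velocities of the components joined at each merge, and the final means. The internal data of a component depend only on the variables of its own merges.

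Let $d_e$ be the least distance between incoming velocities from different components. Given the earlier variables, each such difference is Gaussian with variance at least $c/n_e$. Since $3/2<d$, the conditional mean of $1+d_e^{-3/2}$ is at most $Cn_e$.

Integrate from the last merge to the first and use (3). This gives $\int\prod(1+d_e^{-3/2})\,d\pi\le C^n$. That controls the squared velocity factors together with a factor $\delta^{-1/4}$ for each accident (a).

*Other accidents.* Now expose the initial velocities one at a time, and then the variables of the merges. It suffices to show that, given the earlier variables, each new accident other than (a) has measure at most $\varepsilon^c$. The weight $\psi_e$ is harmless by its $L^2$ bound. There are $L^{O(1)}$ conditions to consider at each step.

An initial velocity has only to avoid balls and cylinders of radius at most $\delta$. Each condition in (c) confines $t_e$ to an interval of length $O(\delta)$.

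For (d), increase $t_e$ by $h$ with $\omega_e$ fixed. Up to a common translation, this moves $\ell$ by $-hv_{\hat\ell}$. Meeting implies
$$|(x_\ell(0)-x_{\ell'}(0))\wedge(v_\ell-v_{\ell'})|\le2L^2\delta^6,$$
so $t_e$ lies in an interval of length $O(L^2\delta)$.

For (b), assume that (a) does not occur. Write the outgoing velocities as $\bar v+w_i$ with $\sum w_i=0$. As $\omega_e$ varies, $(w_1,w_2,w_3)$ covers a sphere of radius $R\ge c\sqrt\delta$. A difference involving a new velocity has supremum at least $cR$ on this sphere.

A wedge product involving a new velocity is of one of two kinds. Either its quadratic part is a nonzero multiple of $w_1\wedge w_2$, or it is affine and contains the difference of two old regular velocities. Its supremum is at least $cR^2$ or $cR\delta$, respectively.

So each condition forces a polynomial of degree at most two to be below $C\sqrt\delta$ times its supremum. The reflection is rational in $\omega_e$, with denominator bounded above and below. We conclude by the Remez inequality [BG]: for polynomials $P$ of bounded degree on a sphere, $|\{|P|\le a\sup|P|\}|\le Ca^c$. ∎

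## 4. The determinant inequality

Let all vertices of $\sigma$ be real. Each line is then incoming to at most one vertex. So data in $\Omega_\sigma$ define one broken trajectory $X(t)$, continued freely after the last vertices.

At a vertex, let $E$ be the $2d$-dimensional space of displacements of its three particles with zero sum. Let $\mathbf n\in E$ be the outward unit normal of the obstacle, and $R_e$ the reflection. We write $P_U$ for the orthogonal projection on a subspace $U$.

Let $V$ denote the incoming velocities. Differentiating the reflection law gives, for variations $(\xi,\dot\xi)$ of positions and velocities,
$$\xi^+=R_e\xi,\qquad \dot\xi^+=R_e(\dot\xi+K_e\xi),\qquad \langle K_e\xi,\xi\rangle=2|V\cdot\mathbf n|\,\mathrm{II}\Big(\xi-\frac{\xi\cdot\mathbf n}{V\cdot\mathbf n}V\Big).$$
Here $K_e$ is symmetric and $\mathrm{II}$ is the second fundamental form. The obstacle is a cylinder over an ellipsoid in $E$ with axes of order $\varepsilon$. Also $|V\cdot\mathbf n|\asymp b_e$ and $|P_EV|\asymp|u_e|$. Therefore
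$$\langle K_e\xi,\xi\rangle\asymp\frac{b_e}{\varepsilon}\Big|P_E\xi-\frac{\xi\cdot\mathbf n}{V\cdot\mathbf n}P_EV\Big|^2 .\tag{6}$$
Thus $K_e\ge0$ has one eigenvalue at least $c|u_e|/\varepsilon$, and $2d-2$ more at least $cb_e/\varepsilon$.

Vary the initial velocities with $X(-1)$ fixed, and write $\xi=\Sigma\dot\xi$. At time $0$ we have $\Sigma=I$. Give each particle its own clock and process the vertices in any order. Advancing a particle by time $s$ adds to $\Sigma$ the projection on its coordinates multiplied by $s$. This commutes with vertices not involving that particle. A vertex acts by
$$\Sigma\mapsto R_e(\Sigma^{-1}+K_e)^{-1}R_e .$$
Define $D_e=\det(I+K_e\Sigma)\ge1$, using $\Sigma$ just before this step. We record two facts.

* The new matrix is at least $D_e^{-1}R_e\Sigma R_e$.
* A bound $\Sigma\ge aP_U$ is preserved if $U\perp E$, because it is equivalent to $aP_U\Sigma^{-1}P_U\le I$.

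**Lemma 4.** *For any order, which may depend on the data,*
$$\int_{\Omega_\sigma}G^{\otimes n}\prod_eD_e\le C^n .$$

*Proof.* Fix $X(-1)$ and the marks. The Jacobian of $V(0)\mapsto X(T+1)$ has absolute value $\det\Sigma(T+1)\prod D_e$. This is at least $\prod D_e$, since the final free flight gives $\Sigma(T+1)\ge I$.

The map is injective on $\Omega_\sigma$. To see this, take two trajectories with the same endpoints. For a line of duration $h$ put $\Delta=(h,hv)$ and $\varpi=(-|v|^2/2,v)$. Then
$$(\varpi-\varpi')\cdot(\Delta-\Delta')=\tfrac12(h+h')|v-v'|^2 .$$
Sum over all lines and collect the terms at each vertex. The time components cancel by conservation of energy. What remains is
$$-\sum_e(\alpha_e\mathbf n_e-\alpha'_e\mathbf n'_e)\cdot(X_e-X'_e),$$
where $X_e$ is the position of the triple and $\alpha_e\mathbf n_e$ is its velocity jump, with $\alpha_e>0$. By convexity this sum is nonpositive. Hence all velocities agree.

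Finally,
$$G(x+v,v)\le C\langle x\rangle^{-d-1/2}\mathrm e^{-c|v|^2},\qquad |X(T+1)-X(-1)|\le(T+2)|V(0)|.$$
Change variables to $(X(-1),X(T+1))$ and integrate. ∎

The *real part* of a diagram consists of all its particles and its real vertices. Order it by time, and define
$$\mathrm{score}=\#\text{accidents}+\#\text{2-merges}+\sum_{k_e=1}\frac{\log D_e}{\log(1/\delta)} .$$

**Proposition 5.** *Let $\sigma$ have $\rho\le M$ and $q$ non-real vertices. Fix any order of its real part. Then*
$$\int\prod_{\text{real 3-merges}}\Big(\frac{\langle u_e\rangle}{s_e}\Big)^c d\mu_\sigma+\int\varepsilon^{-c\,\mathrm{score}}\,d\mu_\sigma\le C^nC_m^qL^{CM}.$$
*The constants $C,c$ do not depend on $m$, $M$, or the constant in $n+r=O(L)$.*

*Proof.* First let $q=0$. Put $\gamma=1/(2d-2)$ and $\tilde D_e=N^{1-k_e}D_e$. Lemma 4 says that $\int\prod\tilde D_e\,d\mu_\sigma\le C^n$. By Hölder's inequality, for $W\ge0$,
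$$\int\Big(W\prod_{k_e=1}D_e^\gamma\Big)^{\frac1{1+\gamma}}d\mu_\sigma\le C^n\Big(\int W\prod_{k_e\ge2}\tilde D_e^{-\gamma}\,d\mu_\sigma\Big)^{\frac1{1+\gamma}} .\tag{7}$$

Just before $e$, the matrix $\Sigma$ dominates the projection on translations of the current components. It also dominates $s_e$ times the projection on the three colliding particles.

At a 3-merge, its compression to $E$ is therefore at least $c/n_e$. Hence $D_e\ge c|u_e|b_e^{2d-2}(n_e\varepsilon)^{1-2d}$, and
$$b_e\tilde D_e^{-\gamma}\le Cn_e^{3/2}|u_e|^{-\gamma}.\tag{8}$$

At a 2-merge, all eigenvalues of the compression are at least $s_e$, and $d$ of them are at least $c/n$. Fiedler's inequality [F] states that $\det(S+S')\ge\prod(\lambda_i+\lambda'_i)$ for nonnegative symmetric matrices whose eigenvalues are listed in the same order. Apply it to $K_e$ and the inverse of the compression:
$$D_e\ge c\Big(1+\frac{|u_e|s_e}\varepsilon\Big)\Big(\frac{b_es_e}\varepsilon\Big)^{d-1}\Big(\frac{b_e}{n\varepsilon}\Big)^{d-1}.$$
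Using $1+x\ge x^{3/4}$, we obtain
$$\varepsilon^{-1/2}b_e\tilde D_e^{-\gamma}\le L^C\varepsilon^{\gamma/4}(1+|u_e|^{-1/2})\,s_e^{-7/8}.\tag{9}$$
This removes the divergent rate of close pairs.

Insert (5), (8) and (9) in (7). Apply (3) and Lemma 3, with $\psi_e=s_e^{-7/8}$ at 2-merges.

* For the first integral, take $W=\prod_{k_e=3}\langle u_e\rangle^\gamma s_e^{-1/4}$, and $\psi_e=s_e^{-1/4}$ at 3-merges.
* For the second, take $W=\varepsilon^{-c(\#\text{accidents}+\#\text{2-merges})}$ and split the right side of (7) into at most $r!$ time orders. At 3-merges take $\psi_e=r\,\mathrm e^{-r(t_e-t')}\mathbf 1_{t_e\ge t'}$, where $t'$ is the time of the preceding vertex, or $0$. On the set with this time order, $1\le \mathrm e^{rT}r^{M-r}\prod_{k_e=3}\psi_e$. This absorbs the factor $r!$.

Now let $q>0$. Both integrands are invariant under translations of each component $H$ of the real part. As a function of that translation, the spatial weight of $H$ is at most $C^{|H|}$ times its integral. Add the non-real vertices last, and integrate the relative translations as in (5). By tameness, a 3-merge contributes at most $C_mN^{-2}$ and a 2-merge at most $C_m\varepsilon^d\le C_mN^{-1}$. This reduces the claim to $q=0$. ∎

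## 5. Diagrams of logarithmic size have few cycles

**Lemma 6.** *For each $k$ there is $k_1$ such that the following holds for every $A$ and all large $N$. Let a diagram of real vertices have at most $AL$ particles and vertices, initial speeds at most $L$, and score at most $k$. Then it has at most $k_1$ cyclic vertices, and at most $k_1$ vertices with two incoming velocities less than $\delta$ apart.*

*Proof.* Use the time order.

**Step 1: entries.** An *entry* is a regular line ending at a cyclic vertex. We show that it suffices to bound the number of entries.

A *spell* of a particle is a maximal sequence of its consecutive vertices that are all cyclic. Each spell starts with an entry, or with one of at most $3k$ lines made irregular by accidents. Between successive endpoints of spells, the particles currently in a spell collide only with each other. So [BFK] bounds the number of cyclic vertices in terms of the number of spells.

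This also bounds the number of irregular lines. The second assertion follows, since regular velocities are $\delta$-separated.

**Step 2: bursts.** A *run* is a maximal sequence of vertices with successive time gaps at most $\delta^7$. Split each run into *bursts*, its classes of vertices connected through shared particles. During the run, all lines incident to a burst are within $L^C\delta^7\le\delta^6$ of each other. By Lemma 2(i), each burst has at most $16+35k$ entries.

Call a burst *bad* if either of the following holds:

* it contains a merge, and its run contains an accident or a 2-merge;
* the product of $D_e$ over its non-merging vertices exceeds $\delta^{-1}$.

By (c), an ordinary vertex is the first of its run. Hence there are at most $3k$ bad bursts. A good burst either has no merge, or begins with an ordinary vertex that is the only merge of its run.

**Step 3: good bursts.** We claim that each non-merging vertex of a good burst has $b_e\le C\delta^{91}$. If the burst has no merge, we claim also that $|u_e|<\delta^2$.

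Let $I_0$ be the triple of the initial merge, or the empty set if there is none. Let $U$ be the space of displacements of the other particles of the burst. At the start of the run $\Sigma\ge\delta^7P_U$. Neither the merge nor other bursts affect this bound.

Before each non-merging vertex of the burst we thus have $\Sigma\ge\delta^8P_{U'}$, where $U'$ is the image of $U$ under the intervening reflections. Since $D_e\le\delta^{-1}$,
$$\langle K_e\xi,\xi\rangle\le\delta^{-9}|\xi|^2\qquad(\xi\in U').\tag{10}$$

We prove the claim by induction, together with $\|P_{U'}-P_U\|=o(1)$. The earlier non-merging vertices of the burst have changed velocities by $O(\delta^{90})$ in total. By (b), the triple $I_0$ left its obstacle with normal speed at least $c\delta$, so it cannot return.

Hence $e$ involves a particle outside $I_0$. Choose a unit vector $\xi$ supported on that particle and orthogonal to $P_EV$. Applying (6) and (10) to $P_{U'}\xi=\xi+o(1)$ gives $b_e\le C\varepsilon\delta^{-9}=C\delta^{91}$.

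If $|u_e|<\delta^2$, then by (b) the vertex involves no particle of $I_0$. So $R_eU=U$, and $\|P_{U'}-P_U\|$ is unchanged.

If $|u_e|\ge\delta^2$, then (6) and (10) give $|P_{U'}\mathbf n|\le C\delta^{89}$. So the reflection changes $P_{U'}$ by $O(\delta^{89})$. This case cannot occur when $I_0$ is empty, because then $\mathbf n\in U'=U$. The claim follows.

**Step 4: counting.** Cut the sequence of runs after each run containing a bad burst. This gives at most $3k+1$ stages. At the start of a stage, let $j$ be $3k$ plus the number of previous entries. At most $j$ particles are then on irregular lines.

Let $\mathcal C$ be the set of particles whose velocity is at distance less than $\delta/2$ from that of another particle. Then $|\mathcal C|\le2j$. During the stage, remove a particle from $\mathcal C$ when it takes part in a merge. By (b) and Step 3, at the start of each run of the stage, each particle outside $\mathcal C$ has velocity at least $\delta/3$ from all others.

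A good burst without a merge therefore involves only particles of $\mathcal C$.

Consider a good burst with a merge and further vertices. Each of its particles outside $I_0$ lies in the component of an incoming line of the merge, and is within $\delta^6$ of that line. By (c), their velocities differ by less than $\delta^2$. So all these particles belong to $\mathcal C$, and the merge removes a member of $\mathcal C$. There are at most $2j$ such bursts.

Each member of $\mathcal C$ makes at most one entry before its removal. Good bursts thus contribute at most $2j+6j$ entries in the stage. Bad bursts contribute at most $3k(16+35k)$. Iterating over the stages bounds the number of entries in terms of $k$. ∎

**Proposition 7.** *For all $A,m$ there is $M$ such that it is likely that every $(A,m)$-diagram has the following properties:*

* *$\rho\le M$;*
* *after deleting at most $M$ lines, its velocities are pairwise at least $\delta$ apart;*
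* *it contains at most $n_0+M$ labels $\le AL$.*

*Proof.* First consider only diagrams with $\rho\le M'$. We shall bound $\rho$ by a constant $M_0$ independent of $M'$. In this proof, constants and the word "bounded" may depend on $A,m,g$ but not on $M'$. For large $N$ we have $L^{CM'}\le N$, so there are at most $N^C$ types.

**Step 1: the real part.** By (4), Proposition 5 and Markov's inequality, it is likely that all these diagrams have bounded score and satisfy $\prod_e\langle u_e\rangle\le N^C$. By Lemma 6, the real part has bounded cycle rank. Moreover, boundedly many vertices have two incoming velocities less than $\delta$ apart.

**Step 2: other orders.** Prescribe two orders for each type. At a 2-merge whose pair has relative speed at least $\delta$, take $\psi_e=\delta\varepsilon^{-1}\chi_e$. In (5) this gains a factor $\varepsilon^{1/2}/\delta$. At all other merges take $\psi_e=1$.

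By Step 1, the remaining factors in (5) have product at most $N^C$. So Lemma 3 and Markov's inequality make it likely that both orders have boundedly many accidents and 2-merges.

**Step 3: the first order.** Add the real vertices first. Then add non-real merges for as long as one is available, and call the result $\mathcal T$. Finish the order arbitrarily. By Steps 1 and 2, $\mathcal T$ has bounded cycle rank and boundedly many irregular lines.

Let $\mathcal A$ be the set of remaining vertices whose incoming lines belong to $\mathcal T$. These three lines lie in one component of $\mathcal T$. Every remaining vertex is tame and has a member of $\mathcal A$ in its past. Each particle lies in the support of at most $C_m$ tame vertices of the diagram. It therefore suffices to bound $|\mathcal A|$.

By Lemma 2(ii), for all but boundedly many $e\in\mathcal A$, the vertex $J(e)$ belongs to a set of bounded size. It remains to bound the largest fibre $J^{-1}(e_0)$.

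**Step 4: the second order.** Discard the at most $3m$ members of this fibre that use an outgoing line of $e_0$. The incoming lines of any other member $e$ lie in the components merged at $e_0$, and not all in the same one. So one of these components, $Y$, contains exactly one incoming line $\ell_e$.

Keeping a fixed fraction of the members, we may assume that $Y$ is the same for all of them, and that the lines $\ell_e$ have disjoint supports.

Define the second order as follows. First build the other components merged at $e_0$; there are at most two. Next add the pasts of the lines $\ell_e$, then the selected vertices $e$, then everything else. All selected vertices except possibly one are 2-merges in this order. Both orders depend only on the type, so Step 2 bounds the fibre. Hence $\rho\le M_0$.

**Step 5: conclusion.** Take $M'=3M_0+2$. Every $(A,m)$-diagram with $\rho>M_0$ contains one with $M_0<\rho\le M'$. If some component has rank above $M_0$, add its vertices in order and keep the first component whose rank exceeds $M_0$. Otherwise take a suitable union of components. So it is likely that no diagram has $\rho>M_0$.

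Step 2 now bounds the number of irregular lines, which gives the second property. If the third fails, the sum over labels in (4) gains a factor $(CL^2/N)^M$. This suffices for large $M$. ∎

## 6. Trees and the kinetic equation

A *segment* is a line restricted to an open time interval after its birth. It is *alive* if the line is real and its particle follows it throughout that interval.

The *stem* of a tree $\ell$ at time $t$ consists of $\ell$ from its birth to $t$, and of the incoming lines of each vertex in its past, from their births to the time of that vertex. Let $|\ell|$ be the number of these vertices.

Given a rate $h(t,z)=O(\langle v\rangle)$ and $\kappa\ge0$, give the tree the weight
$$\exp\Big(\kappa|\ell|-\int_{\rm stem}h\Big).$$
Count each shape with $n$ particles $N^{n-1}/|\mathrm{Aut}|$ times, and integrate against $f_0^{\otimes n}$. Let $w[h,\kappa](t,z)$ be the resulting density of the state of $\ell$ at time $t$.

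Decompose at the last vertex and use the formula for a 3-merge. This shows that $w$ is the increasing limit of the Picard iterates, in exponential form, of
$$(\partial_t+v\cdot\nabla_x+h)w=\mathrm e^\kappa Q^+_\varepsilon(w),\qquad w(0)=f_0 .$$
Likewise, pairs of weighted trees form vertices with a given line at rate $\nu_\varepsilon[w]$. The subscript $\varepsilon$ means that the other two particles are evaluated at their contact positions, within $C\varepsilon$ of $x$.

**Lemma 8.** *There is $\kappa_0>0$ with the following properties.*

*(i) Suppose $\kappa\le\kappa_0$ and $h\ge\nu-a(t)\langle v\rangle$, where $a\ge0$ and $\int_0^T(a+a^2)\le\kappa_0$. Then*
$$w[h,\kappa](t)\le f(t)+C\Big(\kappa+\int_0^ta+o(1)\Big)\phi(t).$$

*(ii) Fix $h,\kappa,m_1$ and $\eta>0$. For large $m$, the trees with $|\ell|\le m_1$ that are not $m$-tame contribute at most $\eta\phi$.*

*(iii) Given $\eta>0$, for large $m$ and $N$ the $m$-tame trees contribute at least $f-\eta\phi$ to $w[\nu,0]$.*

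*Proof.* (i) We have $(\partial_t+v\cdot\nabla_x)\phi\ge(c|v|^2-C)\phi$. For $0\le\alpha\le1$, conservation of energy and uniform continuity give
$$\mathrm e^\kappa Q^+_\varepsilon(f+\alpha\phi)-Q^+(f)\le C(\alpha\langle v\rangle+\kappa+o(1))\phi .$$
Therefore $f+\alpha(t)\phi$ is a supersolution if $\alpha(0)=0$ and
$$\alpha'=C(1+a^2)\alpha+C(a+\kappa+o(1)).$$
For small $\kappa_0$ the solution stays below $1$ and obeys the stated bound.

(ii) There are finitely many shapes. Parametrize each one backwards by the times, the directions $\omega_e$, and the two discarded outgoing velocities $v_i$ at each vertex. The integrand is at most
$$C\langle x\rangle^{-d-1}\exp\Big(-\tfrac34\beta\Big(|v|^2+\sum|v_i|^2\Big)\Big).$$
If the tree is not tame, then either $|v|^2+\sum|v_i|^2>m^2$, or two incoming velocities at some vertex are within $1/m$. Given the preceding parameters, the second event confines the two new velocities to an $O(1/m)$-neighbourhood of an affine subspace of codimension $d$. Both contributions, divided by $\phi$, tend to zero uniformly.

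(iii) By (i) and the linear estimate of §2, the $j$-th iterate for $w[\nu,0]$ differs from $f$ by at most $C(2^{-j}+o(1))\phi$. It involves finitely many shapes. Now apply (ii). ∎

## 7. Survival estimates

An *$(A,m)$-frame up to time $t$* consists of the following deterministic objects:

* a set $B$ of at most $AL$ labels, their initial data, and a diagram $\mathcal D$ on these particles;
* a family $\Gamma$ of segments in $[0,t]$, on distinct $m$-tame lines of $\mathcal D$;
* at most $AL$ *tests*. A test is a number $m'\le m$ together with a segment $I$ in $[0,T]$ on an $m'$-tame line of $\mathcal D$.

All these segments must have disjoint time intervals whenever they lie on the same line.

A *killer* of a test is an $m'$-tame vertex on $I$ whose other two incoming lines are supported outside $B$. Its *free support* is the union of these two supports. Let $\lambda_I\le C_{m'}|I|$ be the total mass of killers, with trees counted as in §6 and given weight $1$.

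**Property $\mathbf S(t,h)$.** For all $A,m$ and $\eta>0$ there is a likely event $\mathcal G$ such that, for large $N$ and every $(A,m)$-frame up to time $t$,
$$P_{N-|B|}\big(\mathcal G,\ \mathcal D\text{ is an }(A,m)\text{-diagram},\ \Gamma\text{ is alive},\ \text{no test has a killer}\big)\le N^\eta\,\mathrm e^{-\int_\Gamma h}\prod_{\rm tests}(1-\lambda_I+\lambda_I^2).\tag{11}$$
The probability is over the particles outside $B$. The event refers to the flow of all $N$ particles.

Our goal is $\mathbf S(T,\nu)$.

**Lemma 9.** *$\mathbf S(0,\nu)$ holds.*

*Proof.* Here $\Gamma$ is empty. Take $\mathcal G$ from Proposition 7. If the event in (11) is nonempty, all but $M$ lines of $\mathcal D$ have $\delta$-separated velocities. Discard the tests on the exceptional lines. Since $1-\lambda+\lambda^2\ge\mathrm e^{-\lambda}$, this costs a constant factor.

**Overlaps.** Consider two different killers, of given tests, with intersecting free supports. Regard the one or two tested lines as fixed regular initial lines forming a single component. The killers then generate a diagram of bounded size with a cyclic vertex. The argument of Lemma 2(ii), applied to the first such vertex, shows that there is an accident or a 2-merge.

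Tameness excludes (a). The other accidents have measure at most $\varepsilon^c$ by the second part of the proof of Lemma 3, which applies with the tested lines held fixed. A tame 2-merge contributes $O(\varepsilon^{1/2})$ in (5). So overlapping pairs of killers have mass $O(\varepsilon^c)$.

The same bound holds for a killer together with an initially forbidden triple meeting its free support. If they share one or two particles, the extra factor is $CN^2\varepsilon^{2d}$ or $CN\varepsilon^d$. If they share three, two initial positions in the killer are within $C\varepsilon$. This confines the time of the vertex first joining those two lines to an interval of length $O(\varepsilon)$.

**Conditioning.** Enumerate the tests. Let $P'_n$ be $f_0^{\otimes n}$ conditioned to contain no forbidden triple and no killer of the first $j-1$ tests. Let $Z_n$ be its normalizing constant.

We claim that $Z_{n+1}/Z_n\ge1-\varepsilon^{1/2}$ for $n<N$. By induction on $n$, the marginals of $P'_n$ of bounded order are at most twice the product density. So a new particle completes an excluded pattern with probability at most $C(\varepsilon+L/N)\le\varepsilon^{1/2}$, proving the claim.

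Let $X$ count the killers of the $j$-th test $I$ under $P'_{N-|B|}$. A union bound over the excluded patterns meeting a killer gives
$$\mathbb EX\ge(1-o(1))\lambda_I-O(L\varepsilon^c).$$
Separating disjoint and overlapping pairs gives $\mathbb E\binom X2\le\lambda_I^2+O(\varepsilon^c)$. Hence, uniformly,
$$P'_{N-|B|}(X=0)\le1-\mathbb EX+\mathbb E\tbinom X2\le(1+o(1))(1-\lambda_I+\lambda_I^2).$$
Multiply over the at most $AL$ tests. ∎

Let $\tau>0$ be a small constant, independent of $t$, such that
$$\tau^{-1/4}\ge a_0,\qquad 3\tau^{3/4}+9\tau^{1/2}\le\kappa_0 .$$
One further smallness condition appears in Lemma 11. Put $t_*=\min(t+\tau,T)$.

**Lemma 10.** *Assume $\mathbf S(t,\nu)$. For all $A,m$ there is $A'$ such that the following is likely. For every $(A,m)$-diagram $\mathcal D$, adding the real vertices of its particles up to time $t_*$, with their pasts, adds fewer than $A'L$ vertices.*

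*Proof.* We exclude, for large $A'$, the following pairs $\mathcal D\subset\mathcal D'$. The diagram $\mathcal D'$ is obtained by adding the pasts of at most $AL$ such vertices, and the number of added vertices lies in $[A'L,4A'L]$.

This suffices. First take $\mathcal D$ to be a single particle of the earliest real vertex whose past has at least $A'L$ vertices. That past has at most $3A'L+1$ vertices, so it is excluded. Thus all individual pasts up to $t_*$ have size $O(L)$. For a general $\mathcal D$, increase $A'$ and add the histories of its particles one at a time.

By Proposition 7 we may assume that $\rho(\mathcal D')$ is bounded.

**The core.** For an added vertex, let $o_e$ be the number of its outgoing lines that end at a vertex of $\mathcal D'$. At most $AL$ added vertices have $o_e=0$. Also $\sum(o_e-1)\le\rho$, so $\sum(o_e-1)_+\le2AL$.

Call an added vertex *marked* if $o_e\ne1$ or if it has an incoming line in $\mathcal D$. There are at most $7AL$ marked vertices. Fix $m_1$. Call an added vertex a *core vertex* if its past contains a marked vertex or has more than $m_1$ vertices. Let $r$ be the number of core vertices.

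The other added vertices form trees with at most $m_1$ vertices each. Their supports are disjoint from each other and from $\mathcal D$. Each is attached to the rest only by its final line, which enters a core vertex. Call these trees *feeders*.

A *source* is a core vertex with no incoming line born at a core vertex. Unmarked sources have disjoint pasts, each with more than $m_1$ added vertices. At any time, the number of lines running between two core vertices is at most the number of sources plus $\sum(o_e-1)_+$. This sum is at most
$$K=4A'L/m_1+9AL .$$
Hence $\sum s_e\le TK$ over the core vertices that are not sources. If $r\ge4K$, then in any order at least $r/4$ core vertices are 3-merges of the real part with $s_e\le4TK/r$.

**The estimate.** Apply (2) and $\mathbf S(t,\nu)$ to $\mathcal D'$, with $\eta=1$ and no tests. Take for $\Gamma$ the stems of the $m_2$-tame feeders, cut at time $t$. Insert a factor $\mathrm e^{\kappa_0}$ for each feeder vertex, and compensate by $\mathrm e^{-\kappa_0(A'L-r)}$.

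Sum and integrate over each feeder with its final line fixed. Use Lemma 8(i) with $h=\nu\mathbf 1_{[0,t]}$ on $[0,t_*]$, and Lemma 8(ii) with $m_2$ large. The resulting density is at most $C\phi$, with $C$ independent of $m_1$.

So each feeder may be replaced by an initial line with density $CG$. The bound on $\sum s_e$ survives this replacement, since it used only lines between core vertices.

Apply the count (4) and the first bound of Proposition 5 to the reduced diagram. On a likely event, the expected number of pairs is at most
$$N^{C(A,m)}\,\mathrm e^{-\kappa_0A'L}\sum_{r\ge1}C^r\min(1,K/r)^{cr}\le N^{C(A,m)}\,\mathrm e^{-\kappa_0A'L+C'K}.$$
Here $C'$ and $C(A,m)$ are independent of $A'$ and $m_1$. Choose $m_1\ge8C'/\kappa_0$, then $m_2$, and finally $A'$ large. The bound is then $O(N^{-g})$. ∎

**Lemma 11.** *$\mathbf S(t,\nu)$ implies $\mathbf S(t_*,\nu)$.*

*Proof.* Put $h_a=\nu-a\langle v\rangle\mathbf 1_{(t,t_*]}$. Since $h_{a_0}\le0$ on $(t,t_*]$, property $\mathbf S(t_*,h_{a_0})$ holds. We prove
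$$\mathbf S(t_*,h_a)\ \Longrightarrow\ \mathbf S(t_*,h_{a/2})\qquad(0<a\le a_0).\tag{12}$$
This suffices. The total duration of $\Gamma$ is at most $4ATL$ and its speeds are at most $m$. So, for small $a$, replacing $h_a$ by $\nu$ in (11) costs at most $N^\eta$.

Fix $A,m$ and a small $\eta$. Choose successively a large $m_0\ge m$, and small $\Delta,\zeta,\eta'>0$. Divide the segments of $\Gamma$ into $O(L)$ *pieces* $I$ of duration at most $\Delta$. We consider their $m_0$-tame killers.

**Step 1: every killer is intercepted.** Suppose the event in (11) occurs. Select a maximal family of killers with disjoint free supports, at most one for each piece. The other pieces have no killer supported outside the selected ones.

Adding the selected killers and their pasts to $\mathcal D$ gives an $(A_1,m_1)$-diagram $\mathcal D_1$, for fixed $A_1,m_1$.

A selected killer is not real, because its piece is alive. So the stems of its two trees are not both alive. At the first time of failure, one of their lines ends at a real vertex not in $\mathcal D_1$. Call this vertex the *interceptor*. Both stems are alive until its time.

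We include in $\mathcal G$ the events of Lemma 10 and Proposition 7 needed here. Adding all interceptors and their pasts then gives an $(A_2,m_1+1)$-diagram with $\rho\le M$. By the third property in Proposition 7, the number of components drops by at most $M+1$.

Add the interceptors, with their pasts, in time order. At most $2M+1$ steps create a cycle or join old components. At every other step, the two further incoming lines of the interceptor are trees on disjoint sets of new particles.

One vertex intercepts at most three killers. At most $A_2L/m_2$ of the new pairs of trees have more than $m_2$ vertices. So all but at most $6M+3+A_2L/m_2$ selected killers are intercepted by two new trees with at most $m_2$ vertices, and all these trees are disjoint. Call these killers *certified*, and the others *exceptional*.

Choose $m_2$ so large that inserting a factor $\zeta$ for each exceptional killer costs at most $N^\eta$.

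**Step 2: a larger frame.** Add to $B$ and $\mathcal D$ all selected killers, and the interceptors of the certified ones, with their pasts and supports. Keep the old tests. Turn each piece without a selected killer into a test with parameter $m_0$.

Replace $\Gamma$ by the following segments, for each certified killer:

* its two stems, up to the time of interception;
* the stems of those of its two intercepting trees that are $m_3$-tame.

Here $m_3$ is large. Apply (2) and $\mathbf S(t_*,h_a)$ to this frame, including the corresponding likely event in $\mathcal G$.

Now sum over labels, shapes and data, dropping disjointness. The sum factorizes over the pieces. The left side of (11) is at most
$$2N^{2\eta}\prod_{\text{old tests}}(1-\lambda_I+\lambda_I^2)\prod_{\text{pieces}}\big(1-\lambda_I+\lambda_I^2+\zeta\lambda_I+\lambda'_I\big),\tag{13}$$
where $\lambda'_I$ is the mass of killers together with their interceptors, weighted by $\mathrm e^{-\int h_a}$ on the new segments.

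**Step 3: one piece.** By Lemma 8(i),(ii), for large $m_3$, intercepting pairs hit a given line at time $s$ at weighted rate at most
$$h_a+C(a\mathbf 1_{s>t}+\eta')\langle v\rangle .$$

Fix a killer with vertex time $s_1$. Let $H(s)$ be the integral of $h_a$ over its stems up to time $s$. Let $Y(s)$ be the integral of $\langle v\rangle$ over the part of its stems in $(t,s]$. The weighted mass of its interceptors is at most
$$\int_0^{s_1}\mathrm e^{-H}(H'+CaY')\,ds+C_{m_0}\eta' .$$
For $s>t$ we have $H(s)\ge H(t)-a_0Y(s)$. Also $Y\mathrm e^{a_0Y}\le\tau^{1/4}\exp(2\tau^{-1/4}Y)$. So this mass is at most
$$1-\mathrm e^{-H(s_1)}+Ca\tau^{1/4}\mathbf 1_{s_1>t}\exp\big(-H(t)+2\tau^{-1/4}Y(s_1)\big)+C_{m_0}\eta' .\tag{14}$$

Integrate (14) over the killers of $I$. The first term gives $\lambda_I$.

Since $h_a\le\nu$, Lemma 8(iii) shows that $\mathrm e^{-H(s_1)}$ integrates to at least $\int_I\nu-\eta|I|$, if $m_0$ is large. Here we also use that requiring separated velocities at the killer removes a mass tending to zero as $m_0\to\infty$.

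The last exponential in (14) is the stem weight for the rate
$$\nu\mathbf 1_{[0,t]}-2\tau^{-1/4}\langle v\rangle\mathbf 1_{(t,t_*]} .$$
Lemma 8(i) applies to this rate, by the choice of $\tau$. So that term integrates to at most $C_*a\tau^{1/4}\int_{I\cap(t,t_*]}\langle v\rangle$.

The constant $C_*$ depends only on the model, $f$ and $T$. In particular it does not depend on $m_0$. We require $C_*\tau^{1/4}\le1/2$. For small $\eta'$ we then obtain
$$\lambda_I-\lambda'_I\ge\int_Ih_{a/2}-2\eta|I| .$$

For small $\Delta$ and $\zeta$, we also have $\lambda_I^2+\zeta\lambda_I\le\eta|I|$. The product over pieces in (13) is therefore at most
$$N^{12AT\eta}\exp\Big(-\int_\Gamma h_{a/2}\Big).$$
Since $\eta$ is arbitrary, (12) follows. ∎

## 8. Proof of Theorem 1

Lemma 9 and finitely many applications of Lemma 11 give $\mathbf S(T,\nu)$. Lemma 10 then holds with $t_*=T$. Applied to a single particle, it proves part 3.

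Fix $j$, $\zeta$ and $t\le T$. Put $k=j\lceil A_0L\rceil$, with $A_0$ large, and then choose $\eta>0$ small.

Apply Lemma 10 to the diagram consisting of the particles $1,\dots,k$ and no vertices. Apply Proposition 7 to the union of their histories up to time $t$. On a likely event, this union has $O(L)$ vertices, bounded cycle rank, and at least $k-O(1)$ components.

So, for large $m_1$, there is a set $J$ of at most $\eta L$ labels such that the remaining particles among $1,\dots,k$ follow disjoint trees with at most $m_1$ vertices each. For small $\eta$ there are at most $N$ possible sets $J$.

Fix $J$. Apply (2) and $\mathbf S(T,\nu)$ to the stems of the tame trees, and then Lemma 8(i),(ii). On the event just described, intersected with a likely event, the joint density of $(z_i(t))_{i\le k,\,i\notin J}$ is at most
$$2N\prod_i(f+\eta\phi)(t,z_i)\le N^2\prod_i\tilde f(z_i).$$
Here $\tilde f$ is $(f+\eta\phi)(t)$ normalized to have mass $1$. It satisfies $\|\tilde f-f(t)\|_{L^1}\le C\eta$.

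Let $\varphi$ be a measurable function of $j$ states with $|\varphi|\le1$. Let $S$ be its average over the $k/j$ consecutive blocks of the first $k$ particles at time $t$. At most $\eta L$ blocks meet $J$.

Hoeffding's inequality [H] bounds by $2\mathrm e^{-n\zeta^2/2}$ the probability that an average of $n$ independent variables in $[-1,1]$ deviates from its mean by $\zeta$. Applied to the other blocks, it gives
$$P_N\Big(\Big|S-\int\varphi f(t)^{\otimes j}\Big|>\zeta\Big)\le O(N^{-g})+2N^3\mathrm e^{-c\zeta^2A_0L}=O(N^{-g}),\tag{15}$$
if $A_0$ was chosen large enough. This is uniform in $t$ and $\varphi$.

The marked particles are exchangeable, so $\mathbb ES=\int\varphi F_N^{(j)}(t)$. Taking the supremum over $\varphi$ gives
$$\limsup_{N\to\infty}\ \sup_{t\le T}\|F_N^{(j)}(t)-f(t)^{\otimes j}\|_{L^1}\le\zeta .$$
This proves part 1.

For part 2, take $j=1$. Given the unordered configuration at time $t$, the first $k$ particles are a uniform sample without replacement. Hoeffding's inequality also holds for such samples. So $S$ is within $\zeta$ of the full empirical average, except with probability $O(N^{-g})$. Together with (15), this proves part 2. ∎
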